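\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\gh}{\mathfrak g}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\perm}{perm}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp band structure and macroscopic cycles]{Sharp band structure and macroscopic cycles for a model of spatial random permutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

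\begin{abstract}
Give each permutation of a lattice box of side $N$ the weight $\exp(-\beta\sum_x|x-\pi(x)|)$. Fyodorov and Muirhead showed that the mean displacement has order $\ell=\min\{1/\beta,N\}$. We determine the law of each individual jump, in every dimension $d$ and uniformly in $N$ and $\beta\le1$, with an error of the optimal order $\ell^{-d}$. In particular the mean displacement is $(d/\beta)(1+O(\beta^d+1/(\beta N)))$, and the crossover function is analytic.

For $d\ge3$ our estimate holds for jumps of every length. In these dimensions we also prove that cycles are macroscopic for each small fixed $\beta$, and that their lengths have a Poisson--Dirichlet limit as $\beta\to0$ and $N\to\infty$ at arbitrary relative rates. The proof imposes the permutation constraint one site at a time, and uses stable polynomials to compare each step with the elimination of a vertex from an electrical network.
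\end{abstract}
\maketitle

\section{Introduction}

In a \emph{spatial random permutation} the points being permuted lie in a metric space, and long jumps are penalised. Two basic questions are how far a point moves in one step (the \emph{band structure}), and how long its cycle is. We address both for the model studied by Fyodorov and Muirhead \cite{FM}. Let $V=\{1,\dots,N\}^d$ and $\beta\in(0,1]$, let $|\cdot|$ be the Euclidean norm, and give each bijection $\pi:V\to V$ the probability
\[
P(\pi)=P^N_\beta(\pi)\propto\prod_{x\in V}A_{x\pi(x)},\qquad A_{xy}:=e^{-\beta|x-y|}.
\]
The mean displacement is $D^N_\beta:=N^{-d}\sum_xE|x-\pi(x)|$. The natural length scale and small parameter are
\[
\ell:=\min\{1/\beta,N\},\qquad \eps:=\ell^{-d}.
\]

The main theorem of \cite{FM} states that $D^N_\beta=\Theta(\ell)$ as $\beta\to0$ and $N\to\infty$, and that $D^N_{\kappa/N}/N$ has a limit $f^d(\kappa)$ for all but countably many $\kappa$. For $d=1$ it is also shown there that $f^1$ is smooth, and that $\beta D^N_\beta=1+O(\beta^{1/2}+(\beta N)^{-1/2})$ when $1/N\ll\beta\ll1$.

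We compare the law of $\pi(x)$ with the \emph{Sinkhorn scaling} of $A$. This is the doubly stochastic matrix
\[
p_{xy}:=s_xs_yA_{xy},
\]
where $s\in(0,\infty)^V$ is the unique minimiser of $\frac12s^{\mathsf T}As-\sum_x\log s_x$ (recall that the kernel $e^{-|x-y|}$ is positive definite). It satisfies $p_{xy}\asymp\eps e^{-\beta|x-y|}$, see Lemma~\ref{l:scale}. Here and below, $c,C>0$ and the constants implicit in $O(\cdot)$ and $\asymp$ depend only on $d$. The estimates in the next three theorems hold for all $N\ge1$ and $\beta\in(0,1]$.

\begin{theorem}[Law of a jump]\label{t:local}
Let $d\ge1$. For all $x,y\in V$,
\begin{equation}\label{e:local}
1-C\eps(1+\beta|x-y|)^2\le\frac{P(\pi(x)=y)}{p_{xy}}\le1+C\eps .
\end{equation}
If $d\ge3$ then, for all $x,y\in V$,
\begin{equation}\label{e:lro}
P(\pi(x)=y)=p_{xy}\,(1+O(\eps)).
\end{equation}
\end{theorem}

Thus in every dimension, and for every site $x$, the law of $\pi(x)$ is within $O(\eps)$ of $p_{x\cdot}$ in total variation and has exponential tails on the scale $1/\beta$.

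For $\kappa\ge0$ let $u_\kappa$ be the positive continuous function on $[0,1]^d$ with $u_\kappa(x)\int e^{-\kappa|x-y|}u_\kappa(y)\,dy=1$ for all $x$; its existence and uniqueness are checked in Section~\ref{s:final}. Put
\[
f^d(\kappa):=\iint_{[0,1]^d\times[0,1]^d}|x-y|\,e^{-\kappa|x-y|}u_\kappa(x)u_\kappa(y)\,dx\,dy .
\]

\begin{theorem}[Mean displacement]\label{t:mean}
Let $d\ge1$. Then
\begin{equation}\label{e:mean}
D^N_\beta=\frac d\beta\Big(1+O(\beta^d)+O\Big(\frac1{\beta N}\Big)\Big)
\qquad\text{and}\qquad D^N_\beta=Nf^d(\beta N)+O(1).
\end{equation}
The function $f^d$ is real-analytic on $[0,\infty)$ with strictly negative derivative. Moreover $f^d(0)=\iint|x-y|\,dx\,dy$, and $f^d(\kappa)=d/\kappa+O(\kappa^{-2})$ as $\kappa\to\infty$.
\end{theorem}

For $I\subseteq V$ let $\pi_I$ be the permutation of $I$ given by the first return of $\pi$ to $I$. Let $C^N_\beta$ be the expected number of sites in the cycle of a uniformly chosen site.

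\begin{theorem}[Macroscopic cycles]\label{t:cycles}
Let $d\ge3$. For every $I\subseteq V$, the law of $\pi_I$ is within $C|I|^2\eps$ of the uniform law in total variation. In particular
\[
C^N_\beta=\big(\tfrac12+O(\eps)\big)N^d .
\]
If $\beta\to0$ and $N\to\infty$, at any relative rate, then the ordered cycle lengths divided by $N^d$ converge in law to the Poisson--Dirichlet distribution with parameter $1$.
\end{theorem}

\begin{remark}
For $d\ge2$, Theorem~\ref{t:mean} identifies the constant in the estimate $\Theta(1/\beta)$ of \cite{FM}. It also settles two questions raised there: $f^d$ is smooth, so there is no exceptional set, and $D^N_\beta\sim D^N_0$ when $\beta N\to0$. For $d=1$ it squares both error terms of \cite{FM}. The errors $O(\eps)$ in Theorem~\ref{t:local} and $O(\beta^d)$ in \eqref{e:mean} cannot be replaced by $o(\cdot)$, see Remark~\ref{r:sharp}.
\end{remark}

\begin{remark}
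Theorem~\ref{t:cycles} gives $C^N_\beta\ge N^d/3$ for every small \emph{fixed} $\beta$ and all large $N$. This proves the existence of the macroscopic phase conjectured for $d\ge3$ in \cite[Section 1.4]{FM}. (The macroscopic order is written there as $\Theta(N)$; when length is the number of sites, the correct order is the volume.) We do not prove that the transition occurs at a single threshold.
\end{remark}

\subsection{Relation to earlier work}

In the regime where $\beta N$ stays bounded, the one-dimensional model is well understood. Mukherjee \cite{M16a,M16b} found the permuton limit and the law of the short cycles. Determinantal asymptotics for the partition function go back to McCullagh \cite{Mc}; recent results are due to Tripathi \cite{Tr} and to Duan, Lyu and Powell \cite{DLP}, who also prove a central limit theorem. Sinkhorn scaling, or its continuum version, is central to these works. In their setting $p$ has a spectral gap of order one. Here the gap can be arbitrarily small, because $N$ is unrestricted for given $\beta$.

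For $d=1$ and $\beta N\to\infty$, Zhong \cite{Z1,Z2} obtained displacement bounds, a description of the graph of $\pi$ near the diagonal, and the order of the cycle lengths. Drogin and Hern\'andez \cite{DH} proved exponential localisation of cycles for a family of one-dimensional potentials, and they list delocalisation for $d\ge3$ as a major open question.

For lattice permutations in three dimensions, Poisson--Dirichlet statistics were observed numerically in \cite{GLU}. The closest rigorous results use reflection positivity on even tori. Building on \cite{T,QT}, Klippel, Taggi and Wu \cite{KTW} treat reflection-positive weights that satisfy a Green function condition. They bound from below the spatial average of the two-point function, which is the analogue of the ratio in \eqref{e:local}. For \emph{bipartite} weights they also obtain pointwise lower bounds along the axes, and macroscopic cycles. The present model has free boundary conditions and is not bipartite. Our estimates are pointwise and asymptotically exact, and use no reflection positivity.

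Among related models, the Poisson--Dirichlet law is known when the positions of the points are averaged out \cite{BU,EP}, and infinite cycles are known for the interchange process in $d\ge5$ \cite{ES}. Low-temperature order for the quantum Heisenberg ferromagnet in $d\ge3$ is the subject of the recent preprint \cite{OAI}.

\subsection{Outline of the method: Permutations, stable polynomials and networks}

We first divert a positive fraction of the jumps near one site through a `ghost', in a way that leaves the law of $\pi$ unchanged. Cutting the permutation at the ghost produces about $1/\eps$ \emph{strands}, which are joined to each other uniformly at random. Using the Gaussian formula for permanents, as in \cite{FM}, we reduce the theorems to showing that a given site is likely to lie on a strand, and that two given sites are unlikely to share one. Near the ghost the first fact follows from a switching argument, and this suffices for \eqref{e:local}.

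Far from the ghost we need transience. We start with independent Poisson numbers of directed edges, and condition the sites one by one to have in-degree and out-degree one. The expected numbers of paths between the sites not yet conditioned form an electrical network. The key estimate, Proposition~\ref{p:step}, says that conditioning a site eliminates it from the network, at the price of a small relative change in the conductances \emph{at that site}. These changes accumulate over $\log N$ scales. However, the final law does not depend on the order of conditioning. With a suitable order, the conductances at distance $r$ from the sites of interest lose only a small power of $r$, and $\mathbb Z^d$ stays transient under such a loss when $d\ge3$.

Several tools are borrowed. Ghost sites are a classical device, and conditioned Poisson tables are used for instance in \cite{DLP}. The negative dependence of stable laws is due to Borcea, Br\"and\'en and Liggett \cite{BBL}, and real-rootedness for matchings to Heilmann and Lieb \cite{HL}. Extracting a permanent from a stable polynomial one variable at a time is Gurvits's method \cite{G08}. The Helton--Vinnikov theorem was used to control logarithmic derivatives of stable polynomials in \cite{MSS}, and approximate vertex elimination is familiar from Laplacian solvers \cite{KS}.

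\subsection{Open questions}
\begin{enumerate}
\item For $d\ge3$ and fixed small $\beta$, are the long cycles exactly Poisson--Dirichlet as $N\to\infty$? Our error vanishes only as $\beta\to0$.
\item For $d\le2$ we do not expect \eqref{e:lro} to hold. Can the factor $(1+\beta|x-y|)^2$ in \eqref{e:local} be replaced by $1+\beta|x-y|$ for $d=1$, and by $\log(2+\beta|x-y|)$ for $d=2$?
\item The cycle structure for $d=2$ remains open; see \cite{B} for numerical evidence of a Kosterlitz--Thouless transition.
\end{enumerate}

\subsection{Organisation of the paper}
Section~\ref{s:ghost} sets up the ghost representation. Section~\ref{s:local} contains the estimates valid in all dimensions, and Section~\ref{s:high} the elimination argument for $d\ge3$. The theorems are deduced in Section~\ref{s:final}.

\section{The ghost representation: Poisson edges and stable laws}\label{s:ghost}

\subsection{Sinkhorn scaling}
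Let $M=\lfloor N/\ell\rfloor$ and split $\{1,\dots,N\}$ into $M$ intervals whose lengths differ by at most one. This divides $V$ into \emph{cells}, indexed by $\{1,\dots,M\}^d$, each with diameter $O(\ell)$ and $\asymp1/\eps$ sites. We use repeatedly that
\[
A_{xy}A_{yz}\le A_{xz},\qquad A_{xy}\asymp e^{-|x-y|/\ell},\qquad \sum_{y\in V}(1+|x-y|/\ell)^3A_{xy}\le C/\eps .
\]

\begin{lemma}\label{l:scale}\leavevmode
\begin{enumerate}
\item The function $\log s$ is $\beta$-Lipschitz, and $s_x\asymp\sqrt\eps$.
\item Let $q$ be a matrix on $V$ with $q_{xy}\asymp\eps A_{xy}$ and row sums at most $1$. Then $\|g\|_\infty\le C\|g+q(\one_Sg)\|_\infty$ for all $S\subseteq V$ and $g\in\mathbb R^V$.
\item If $g_x\asymp1$, then $\|\log g\|_\infty\le C\max_x|\log(g_x(pg)_x)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Lipschitz bound follows from $1/s_x=\sum_yA_{xy}s_y$. Restricting this sum to the cell of $x$ gives $1/s_x\ge cs_x/\eps$. So $s\le C\sqrt\eps$, and then the full sum gives $1/s_x\le C/\sqrt\eps$.

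(2) Let $e=\|g+q(\one_Sg)\|_\infty$. We may assume that $m:=\|g\|_\infty=g_x$. The function $h=m+\one_Sg$ is non-negative, and $(qh)_x\le m+e-g_x=e$. For $y$ in the cell of $x$ the rows $q_{y\cdot}$ and $q_{x\cdot}$ are comparable, so $Ce\ge(qh)_y\ge cm-g_y-e$. If some such $g_y$ is negative, this gives $m\le Ce$. Otherwise $h\ge m$ on the cell, and $e\ge(qh)_x\ge cm$.

(3) We have $\log(pg)=\tilde p\log g$ for the stochastic matrix $\tilde p_{xy}=\int_0^1p_{xy}g_y^\tau/(pg^\tau)_x\,d\tau\asymp p_{xy}$. Apply (2) with $S=V$.
\end{proof}

\subsection{The ghost}
Fix $o\in V$ and put $t_0=1/(2p_{oo})\asymp1/\eps$. Add a site $\gh$, and write $\bar U=U\cup\{\gh\}$ for $U\subseteq V$. For $t>0$ and $a,b\in V$ define
\[
q_{ab}=p_{ab}-t_0p_{ao}p_{bo},\qquad q_{a\gh}=q_{\gh a}=\sqrt{tt_0}\,p_{ao},\qquad q_{\gh\gh}=0 .
\]
On $V$ we have $q_{ab}=s_as_b(A_{ab}-\frac12A_{ao}A_{ob})\in[\frac12p_{ab},p_{ab}]$. This matrix is positive definite, being the average of $p$ and a Schur complement of $p$. Also
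\begin{equation}\label{e:rows}
\sum_{b\in\bar V}q_{ab}=1+O(|t/t_0-1|),\qquad a\in V.
\end{equation}

A \emph{configuration} $X$ is a directed multigraph on $\bar V$, loops allowed, with $X_{ab}$ edges from $a$ to $b$. Its \emph{weight} is $\prod_{a,b}q_{ab}^{X_{ab}}/X_{ab}!$. Let $n_a^+$ and $n_a^-$ be the out-degree and in-degree of $a$, and let $Q_a=n_a^+-n_a^-$. For $U\subseteq V$, let $\PP_U$ be the probability measure proportional to the weight on the configurations with
\[
n_a^+=n_a^-=1\quad\text{for all }a\in V\setminus U .
\]
Under $\PP_V$ the $X_{ab}$ are independent Poisson variables. Under $\PP_U$ the edges split into cycles inside $V\setminus U$ and \emph{strands}, that is, directed paths with endpoints in $\bar U$ (possibly equal) and interior in $V\setminus U$. Let $Z_t$ be the normalising constant of $\PP_\emptyset$.

\begin{lemma}[Gluing]\label{l:glue}
Sample $t$ with density proportional to $e^{-t}Z_t$, and then $X$ from $\PP_\emptyset$. Match the edges into $\gh$ with the edges out of $\gh$ uniformly at random, and replace each matched pair $a\to\gh\to b$ by a marked edge $a\to b$. The resulting permutation has law $P$. Given the permutation, a jump $a\to b$ is marked with probability $t_0p_{ao}p_{bo}/p_{ab}$.
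\end{lemma}

\begin{proof}
A permutation with $k$ specified marked jumps is obtained with probability proportional to
\[
\frac1{k!}\int_0^\infty e^{-t}t^k\,dt\prod_{\text{marked}}t_0p_{ao}p_{bo}\prod_{\text{unmarked}}q_{ab}.
\]
The prefactor equals one, and summing over the marks gives $\prod_ap_{a\pi(a)}\propto P(\pi)$.
\end{proof}

Let $\phi'$ be a circularly symmetric complex Gaussian vector on $V$ with $\EE\phi'_a\bar\phi'_b=q_{ab}$, and let $\phi_a=\phi'_a+q_{a\gh}$. Expanding $\EE\exp\sum_a(u_a\phi_a+v_a\bar\phi_a)$ in powers of $u$ and $v$ shows that the total weight of the configurations with degrees $n^+=j$ and $n^-=k$ on $V$ is
\begin{equation}\label{e:wick}
\EE\prod_{a\in V}\frac{\phi_a^{j_a}\bar\phi_a^{k_a}}{j_a!\,k_a!}.
\end{equation}

\subsection{Stable laws}
Call a finitely supported random integer vector $\xi$ \emph{stable} if $\sum_j\xi_j$ is constant and $\EE\prod_jz_j^{\xi_j}\ne0$ whenever all $\im z_j>0$. The following facts are standard \cite{BBL}.

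\begin{lemma}\label{l:stable}
Let $\xi$ be stable.
\begin{enumerate}
\item Translates of $\pm\xi$ are stable, and so is $\xi$ conditioned on the value of a coordinate.
\item If $\xi_i\ge0$, then $\xi_i$ has the law of a sum of independent Bernoulli variables. In particular $\Var\xi_i\le\EE\xi_i$ and $2\PP(\xi_i=0)\PP(\xi_i=2)\le\PP(\xi_i=1)^2$.
\item For $j\ne i$, $\Cov(\xi_i,\xi_j)\le0$ and $r\mapsto\EE[\xi_j\mid\xi_i=r]$ is non-increasing.
\end{enumerate}
\end{lemma}

\begin{proof}
For $-\xi$ substitute $1/\bar z_j$ for $z_j$. If $\xi_i\ge k$, biasing the law by $\xi_i-k$ amounts to differentiating a generating polynomial, which preserves stability by the Gauss--Lucas theorem. By reflection the same holds for $k-\xi_i$ if $\xi_i\le k$. Iterating, we can restrict $\xi_i$ to any interval, up to a positive bias depending only on $\xi_i$. This gives (1). By Hurwitz's theorem $\EE z^{\xi_i}$ has only real zeros, which gives (2) and shows that the support of $\xi_i$ is an interval. The generating polynomial $\Pi$ of a non-negative translate of $\xi$ has $\im(\partial_i\Pi/\Pi)\le0$ when all $\im z_j>0$. Hence $\Cov(\xi_i,\xi_j)=\partial_j\partial_i\log\Pi(\one)\le0$. Applying this after restricting $\xi_i$ to $\{r,r+1\}$ gives the monotonicity.
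\end{proof}

We apply this to the \emph{degree vector} $\xi=(n_a^+,-n_a^-)_{a\in\bar V}$. Replace each factor $q_{ab}^k/k!$ of the weight by $\binom Lk(q_{ab}/L)^k$. In this \emph{binomial model} the generating function of $\xi$ under $\PP_V$ is proportional to $\prod_{a,b}(1+q_{ab}z_a/(Lz'_b))$. So $\xi$ is stable, and remains so after conditioning on any degrees. As $L\to\infty$ all probabilities, moments and generating functions converge, by dominated convergence. The inequalities in Lemma~\ref{l:stable} therefore hold for the degree vector under $\PP_U$, also after further conditioning on degrees.

\subsection{The network of strands}
For $a,b\in\bar U$ let $T^U_{ab}$ be the expected number of strands from $a$ to $b$ under $\PP_U$. Put
\[
m_a^U:=\EE_Un_a^+=\sum_{b\in\bar U}T^U_{ab},\qquad \cE_U(f):=\sum_{\{a,b\}\subseteq\bar U}T^U_{ab}(f_a-f_b)^2 .
\]
Reversing all edges preserves $\PP_U$. Hence $T^U$ is symmetric and $\EE_Un_a^-=m_a^U$.

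\begin{lemma}\label{l:T}\leavevmode
\begin{enumerate}
\item $T^U_{ab}\ge q_{ab}$, and $T^U_{xx}\le CT^U_{ab}$ if $x,a,b\in U$ lie in one cell.
\item $\Var_U(\sum_af_aQ_a)=2\cE_U(f)$. Equivalently, $\Cov_U(Q_a,Q_b)=2(m_a^U\one_{a=b}-T^U_{ab})$.
\item $T^U_{ab}=\Cov_U(n_a^+,n_b^-)+\big(m_a^U\one_{a=b}-\Cov_U(n_a^+,n_b^+)\big)$, and both terms are non-negative.
\item $(T^U_{ab})^2\le T^U_{aa}T^U_{bb}$ for $a,b\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
The edge counts inside $\bar U$ are Poisson, and independent of each other and of the other edges. Deleting a strand shows that
\[
T^U_{ab}=q_{ab}+\sum q_{ac_1}q_{c_1c_2}\cdots q_{c_kb}\,\omega(c_1,\dots,c_k),
\]
where the sum is over sequences of distinct sites of $V\setminus U$, and $\omega\ge0$ does not depend on $a,b$. This gives (1).

A strand from $a$ to $b$ contributes $f_a-f_b$ to $\sum f_aQ_a$. Given the unoriented strands, those with distinct endpoints and non-empty interior are oriented independently and uniformly. This gives (2). Item (3) follows from (2), reversal symmetry and Lemma~\ref{l:stable}.

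By \eqref{e:wick}, the factorial moments of the degrees in $U$ are the moments of $(\phi,\bar\phi)$ under its law biased by $\prod_{a\in U}e^{\phi_a+\bar\phi_a}\prod_{a\in V\setminus U}|\phi_a|^2$. By (3), $T^U_{ab}$ is the mean of $\phi_a(\bar\phi_b-\phi_b)$ under this law. Taking real parts, it is the mean of $2\im\phi_a\im\phi_b$, and (4) follows.
\end{proof}

\section{The model in arbitrary dimension: Order near the ghost}\label{s:local}

Let $t$ be a standard exponential variable independent of $\phi'$, and let $\langle\cdot\rangle$ denote expectation after biasing the law of $(t,\phi)$ by $\prod_a|\phi_a|^2$. By \eqref{e:wick}, $t$ then has the law in Lemma~\ref{l:glue}. Write $\|\cdot\|$ for the associated $L^2$ norm, $\langle\cdot\rangle_t$ for the conditional expectation given $t$, and
\[
\psi_x=1/\phi_x,\qquad\hat\psi_x=\psi_x/\|\psi_x\| .
\]
Before biasing, $\phi$ times an independent uniform phase is a complex Gaussian vector with covariance $p$. The complex Wick formula \cite{R}, $\EE\prod_{a\in I}\phi_a\prod_{b\in J}\bar\phi_b=\perm(p_{I\times J})$ for $|I|=|J|$, therefore gives
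\begin{equation}\label{e:G}
G_{xy}:=\frac{P(\pi(x)=y)}{p_{xy}}=\langle\psi_x\bar\psi_y\rangle .
\end{equation}
Note that $G$ does not depend on $o$. Let $\vartheta_x(t)$ be the $\PP_\emptyset$-probability that $x$ is not on a strand. The aim of this section is the following.

\begin{proposition}\label{p:local}
For all $x\in V$ we have $\|\psi_x\|\asymp1$ and $\|\hat\psi_x-1\|^2\le C\eps+C\langle\vartheta_x(t)\rangle$. If $|x-o|\le\ell$ then $\langle\vartheta_x(t)\rangle\le C\eps$.
\end{proposition}

We first work at fixed $t$, and then show that $t$ is concentrated. Put $\mu_x(t)=\langle\psi_x\rangle_t$.

\begin{lemma}\label{l:fixed}
For all $t>0$ and $x\in V$:
\begin{enumerate}
\item $\langle|\psi_x|^2\rangle_t\le C$ and $0<\mu_x(t)\le C$;
\item $\langle|\psi_x|^2\rangle_t-\mu_x(t)^2\le C\vartheta_x(t)$;
\item $\vartheta_x(t)\le C(tt_0)^{-1/2}$ if $|x-o|\le\ell$;
\item $|t\,\partial_t\log\mu_x(t)|\le1/2$.
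\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z^{jk}$ be the total weight of the configurations with $(n_x^+,n_x^-)=(j,k)$ and all other degrees in $V$ equal to one. By \eqref{e:wick}, $\langle|\psi_x|^2\rangle_t=Z^{00}/Z^{11}$ and $\mu_x=Z^{01}/Z^{11}=Z^{10}/Z^{11}$.

(1) Take a configuration counted by $Z^{00}$. Either add a loop at $x$, or choose $b\ne x$ in the cell of $x$ and replace the edge $b\to b'$ by $b\to x\to b'$. The weight is multiplied by $q_{xx}$ or by $q_{bx}q_{xb'}/q_{bb'}$, and both are at least $c\eps$, also when $b'=\gh$. There are at least $c/\eps$ choices, and the result determines the choice and the original configuration. So $Z^{11}\ge cZ^{00}$. The bound on $\mu_x$ follows by Cauchy--Schwarz.

(2) A configuration counted by $Z^{20}$ has two paths from $x$ to $\gh$. Reversing one of them puts $x$ on a strand, so $2Z^{20}=(1-\vartheta_x)Z^{11}$. (If both paths are single edges, the factor $2$ comes from $X_{x\gh}!$.) Lemma~\ref{l:stable}(2), applied to $n_x^+$ given $n_x^-=0$, gives $(Z^{10})^2\ge2Z^{00}Z^{20}$. Hence $\mu_x^2\ge(1-\vartheta_x)\langle|\psi_x|^2\rangle_t$, and we use (1).

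(3) If $x$ is on a cycle, replace its incoming edge $b\to x$ by $b\to\gh$. This is an injection into the configurations counted by $Z^{10}$. Since $q_{bx}\le Cp_{bo}=C(tt_0)^{-1/2}q_{b\gh}$, we get $\vartheta_x\le C(tt_0)^{-1/2}\mu_x$.

(4) The quantity $2t\,\partial_t\log Z^{j1}$ is the mean of $n_\gh^++n_\gh^-$ under $\PP_{\{x\}}(\,\cdot\mid n_x^+=j,\,n_x^-=1)$. When $j$ goes from $0$ to $1$, the means of $n_\gh^+$ and $-n_\gh^-$ decrease by amounts that sum to one and are non-negative by Lemma~\ref{l:stable}(3). So the mean of $n_\gh^++n_\gh^-$ changes by at most one.
\end{proof}

\begin{lemma}\label{l:t}
We have $\|\psi_x\|\asymp1$ for all $x$, and
\begin{equation}\label{e:tbar}
\bar t:=\langle t\rangle=1+t_0\sum_{a,b\in V}p_{ao}p_{bo}G_{ab}\ge c/\eps .
\end{equation}
For $v\ge0$, the probability that $|t/\bar t-1|>v\sqrt\eps$ is at most $Ce^{-cv}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:fixed}(1), $\|\psi_x\|\le C$, and so $\|(p\psi)_x\|\le C$. The inner product of $\psi_x$ and $(p\psi)_x$ is $\sum_yp_{xy}G_{xy}=1$, so both norms are $\asymp1$. In Lemma~\ref{l:glue}, given that $k$ jumps are marked, $t$ has a Gamma law with mean $k+1$. This gives the identity in \eqref{e:tbar}, and the double sum there is $\|(p\psi)_o\|^2$.

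The polynomial $u\mapsto Z_{ut}/Z_t=\EE_\emptyset u^{n_\gh^+}$ has only negative zeros, by Lemma~\ref{l:stable}(2), Hurwitz's theorem and $Z_0>0$. So $\lambda(t)=\partial_t\log Z_t$ is decreasing and convex on $[0,\infty)$. Moreover
\[
t\lambda(t)=\EE_\emptyset n_\gh^-=\sum_aq_{a\gh}\mu_a(t)\le C\sqrt{tt_0},
\]
so $\lambda(t_1)\le1/2$ for some $t_1\asymp1/\eps$. Let $t_*<t_1$ be the mode of $e^{-t}Z_t$. Then $\lambda(t_*)\le1$, with equality if $t_*>0$. Comparing $\lambda$ with its chord through $t_*$ and $t_1$, and using monotonicity beyond $t_1$, we find
\[
(1-\lambda(t))\operatorname{sgn}(t-t_*)\ge c\min\{\eps|t-t_*|,1\}.
\]
Let $\Psi(u)=c\int_0^u\min\{\eps r,1\}\,dr$. Then $e^{-t}Z_te^{\Psi(|t-t_*|)}$ is non-increasing as $t$ moves away from $t_*$ on either side. So $|t-t_*|$ is stochastically dominated by the law on $(0,\infty)$ with density proportional to $e^{-\Psi}$, and exceeds $v\eps^{-1/2}$ with probability at most $Ce^{-cv}$. The same bound follows for $|t-\bar t|$, and we divide by $\bar t\ge c/\eps$.
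\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:local}]
By Lemma~\ref{l:fixed}(1) and (4), $|\mu_x(t)-\mu_x(\bar t)|\le C|t/\bar t-1|$. So $\mu_x(t)$ has variance $O(\eps)$ by Lemma~\ref{l:t}. With Lemma~\ref{l:fixed}(2) this gives $\|\psi_x\|^2-\langle\psi_x\rangle^2\le C\eps+C\langle\vartheta_x\rangle$. Since $0\le\langle\hat\psi_x\rangle\le1$, we have $\|\hat\psi_x-1\|^2\le2(1-\langle\hat\psi_x\rangle^2)$, and the first claim follows. The second follows from Lemma~\ref{l:fixed}(3), because $t\ge\bar t/2$ outside an event of probability $O(\eps)$.
\end{proof}

\section{Three and more dimensions: Elimination and transience}\label{s:high}

In this section $t$ is fixed, and we remove the restriction that $x$ be close to $o$.

\begin{proposition}\label{p:far}
Let $d\ge3$ and $|t/t_0-1|\le\eps^{9/20}$. Then $\vartheta_x(t)\le C\eps$ for all $x\in V$. Any two distinct sites lie on a common strand with $\PP_\emptyset$-probability at most $C\eps$.
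\end{proposition}

We may assume that $\eps$ is small. Put
\[
\eta=\eps^{2/5},\qquad\delta=C_1\eps,
\]
where $C_1$ will be chosen at the end. We take $\eps$ so small that $\delta\le\eta^2$; the other constants in the argument then do not depend on $C_1$. Call $W\subseteq V$ \emph{good} if
\[
T^W_{aa}\le\delta\quad\text{and}\quad|m_a^W-1|\le\eta\qquad\text{for all }a\in W .
\]
We shall prove by downward induction that every set is good. We write $W\pm i$ for $W$ with the site $i$ added or removed.

\subsection{Conditioning a single site}
The degrees in a good set are close to independent Poisson variables. Recall that the second factorial cumulants of counts $(n_j)$ are $\Cov(n_j,n_k)-\one_{j=k}\EE n_j$.

\begin{lemma}\label{l:poisson}
Let $W$ be good and let $J\subseteq W$ with $|J|\le2$.
\begin{enumerate}
\item The $\PP_W$-probability that $(n_a^\pm)_{a\in J}$ takes given values in $\{0,1,2\}$ is $1+O(\delta)$ times the corresponding probability for independent Poisson variables with means $m_a^W$.
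\item If some of these degrees are conditioned to equal one, then the means of the others change by $O(\eta\delta)$, and their second factorial cumulants change by $O(\eta\delta^{3/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
List these degrees as $(n_j)$, with means $m_j$. Let $g(w)=\EE_W\prod_j(1+w_j)^{n_j}$, and expand $\log g=\sum_{k\ge1}H_k$ in homogeneous polynomials. By Lemma~\ref{l:T}(3) and (4), the coefficients of $H_2$ are $O(\delta)$.

Let $w_j\in(0,1)$ for out-degrees and $w_j\in(-1,0)$ for in-degrees. In the binomial model, stability shows that $g(\lambda w)=\prod_r(1+\lambda\alpha_r)$ with real $\alpha_r$. Hence $|H_k(w)|\le|2H_2(w)|^{k/2}$ for $k\ge2$, and this inequality passes to the limit $L\to\infty$. A polynomial of degree $k$ in at most four variables that is bounded by $1$ on this real box is bounded by $C^k$ on the complex unit polydisc, by Lagrange interpolation in each variable. So $|H_k|\le(C\delta)^{k/2}$ on that polydisc. It follows that $g=e^{H_1+H}$, where $|H|\le C\delta r^2$ on the polydisc of any radius $r\le R:=c\delta^{-1/2}$. Cauchy's formula on the torus $|1+w_j|=1$ gives (1).

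For (2), write $w=(w',w'')$, where $w''$ corresponds to the conditioned degrees. For a function $h$ of $w''$, let $\mathcal Lh$ be the coefficient of $\prod(1+w_j'')$ in $h\exp(\sum m_jw_j'')$, expanded in the variables $1+w''_j$, and normalised so that $\mathcal L1=1$. Then $\mathcal Lw_j''=1/m_j-1=O(\eta)$, and $|\mathcal Lh|\le C\sup_{\|w''\|_\infty\le2}|h|$. The conditional generating function is proportional to $g(w',0)\,\mathcal Lh$, where
\[
h=\exp\big(H(w',w'')-H(w',0)\big).
\]
This function is bounded on the polydisc of radius $R$ and equals $1$ at $w''=0$. Its Taylor expansion in $w''$ therefore gives $\mathcal Lh=1+O(\eta R^{-1}+R^{-2})=1+O(\eta\delta^{1/2})$ for $\|w'\|_\infty\le R$. Cauchy's estimates for the first two derivatives of $\log\mathcal Lh$ at $w'=0$ give (2).
\end{proof}

The next lemma shows that conditioning on a nearly Poisson coordinate of a stable vector acts on covariances like Gaussian conditioning. The important point is that the error involves only the covariances with that coordinate. We use the Helton--Vinnikov theorem \cite{HV}, in the form given in \cite{LPR}:

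\emph{If $\Phi(\lambda,u,\tau)$ is a real homogeneous polynomial with $\Phi(1,0,0)=1$, and $\Phi(\cdot,u,\tau)$ has only real zeros for all real $u,\tau$, then $\Phi=\det(\lambda I+u\mathsf A+\tau\mathsf H)$ for some real symmetric matrices $\mathsf A,\mathsf H$.}

\begin{lemma}\label{l:cond}
Let $\xi$ be stable. Suppose that $K=\xi_i\ge0$ satisfies $|\EE K-1|\le\alpha$ and $\EE K-\Var K\le\alpha^2$ for some $\alpha\le1/2$. Put $c_j=-\Cov(K,\xi_j)$ and $\Gamma(f)=\sum_{j\ne i}c_jf_j^2$. Then, for $F=\sum_{j\ne i}f_j\xi_j$ and $F'=\sum_{j\ne i}f'_j\xi_j$,
\[
\big|\Cov(F,F'\mid K=1)-\Cov(F,F')+\Cov(F,K)\Cov(F',K)\big|\le C\alpha\sqrt{\Gamma(f)\Gamma(f')} .
\]
\end{lemma}

\begin{proof}
By polarisation we may take $f'=f$; write $\Gamma=\Gamma(f)$ and set $f_i=0$. Translate the other coordinates to be non-negative, and let $\Pi$ be the homogeneous generating polynomial of $\xi$. For $z$ near $\one$ with $z_i=1$, write
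\[
\Pi(z+ue_i)/\Pi(z)=\prod_r(1+ua_r(z)),\qquad\sigma_k(z)=\sum_ra_r(z)^k .
\]
The $\sigma_k$ are analytic. At $z=\one$ the $a_r$ are the Bernoulli parameters of $K$, and $\sum a_r^2=\EE K-\Var K$, so $0\le a_r\le\alpha$.

For a real vector $h$ with $h_i=0$, the Helton--Vinnikov theorem gives $\Pi(\lambda\one+ue_i+\tau h)=\det(\lambda I+u\mathsf A+\tau\mathsf H)$. We may take $\mathsf A$ diagonal, with entries $a_r(\one)$ and zeros. Then $\sigma_k(\one+\tau h)=\tr[(\mathsf A(I+\tau\mathsf H)^{-1})^k]$, so the derivatives at $\one$ are
\[
D\sigma_k[h]=-k\tr(\mathsf A^k\mathsf H),\qquad D^2\sigma_k[h,h]=k\sum_{l=0}^k\tr(\mathsf A^l\mathsf H\mathsf A^{k-l}\mathsf H).
\]
Since $\sigma_1(z)$ is the mean of $K$ after biasing by $\prod z_j^{\xi_j}$, we also have $D\sigma_1[h]=-\sum c_jh_j$. If $h\ge0$, then $\Pi(\lambda\one+h)>0$ for $\lambda>0$, so $\mathsf H$ is positive semidefinite and $0\le\tr(\mathsf A^k\mathsf H)\le\alpha^{k-1}\tr(\mathsf A\mathsf H)$. By linearity, for every $h$,
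\begin{equation}\label{e:D1}
|D\sigma_k[h]|\le k\alpha^{k-1}\sum_{j\ne i}c_j|h_j| .
\end{equation}

Now take $h=f$. Let dots denote derivatives at $\tau=0$ along the curve $z_j=e^{\tau f_j}$, so that $\dot\sigma_k=D\sigma_k[f]$ and $\ddot\sigma_k=D^2\sigma_k[f,f]+D\sigma_k[f^2]$. The joint cumulant of $(K,F,F)$ is
\[
\ddot\sigma_1=2\tr(\mathsf A\mathsf H^2)-\Gamma\ge-\Gamma .
\]
This inequality used only stability. Passing to a non-negative translate of $-\xi$ changes the sign of the cumulant and preserves $\Gamma$. Hence also $\ddot\sigma_1\le\Gamma$, that is, $\tr(\mathsf A\mathsf H^2)\le\Gamma$. As $\mathsf A$ is diagonal, $0\le\tr(\mathsf A^l\mathsf H\mathsf A^{k-l}\mathsf H)\le\alpha^{k-1}\tr(\mathsf A\mathsf H^2)$. Together with \eqref{e:D1} and $\sum_{j\ne i}c_j=\Var K\le2$, this gives
\begin{equation}\label{e:D2}
|\dot\sigma_k|\le k\alpha^{k-1}\sqrt{2\Gamma},\qquad|\ddot\sigma_k|\le k(k+2)\alpha^{k-1}\Gamma .
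\end{equation}

After biasing by $e^{\tau F}$, the probability that $K=1$ is
\[
\PP(K=1)\frac{\EE[e^{\tau F}\mid K=1]}{\EE e^{\tau F}}=\prod_r(1-a_r)\sum_r\frac{a_r}{1-a_r}=\exp\Big(-\sum_{k\ge1}\frac{\sigma_k}k\Big)\sum_{k\ge1}\sigma_k .
\]
The series converge uniformly for small complex $\tau$. Take logarithms and differentiate twice. With $\Sigma=\sum_k\sigma_k(\one)$, which is at least $1/2$ and equals $1+O(\alpha)$, we obtain
\[
\Var(F\mid K=1)-\Var F=\sum_{k\ge1}\Big(\frac1\Sigma-\frac1k\Big)\ddot\sigma_k-\frac1{\Sigma^2}\Big(\sum_{k\ge1}\dot\sigma_k\Big)^2 .
\]
By \eqref{e:D2} the right side is $-\dot\sigma_1^2+O(\alpha\Gamma)$, and $\dot\sigma_1=\Cov(F,K)$.
\end{proof}

For small $\alpha$ the lemma extends to conditioned degree vectors: apply it to the binomial model with $2\alpha$ in place of $\alpha$, and let $L\to\infty$.

\begin{proposition}[Elimination of a site]\label{p:step}
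There is a constant $C_0$ such that the following holds with $\gamma=C_0\eta$. Let $W$ be good, let $i\in W$, and let $f:\bar W\to\mathbb R$ be harmonic at $i$, meaning that $\sum_bT^W_{ib}(f_b-f_i)=0$. Then
\[
|\cE_{W-i}(f)-\cE_W(f)|\le\gamma\sum_{b\in\bar W}T^W_{ib}(f_b-f_i)^2 .
\]
\end{proposition}

\begin{proof}
Subtract a constant so that $f_i=0$. Put $F=\sum f_aQ_a$, $Y=\sum f_a^2Q_a$ and $\Gamma=\sum_bT^W_{ib}f_b^2$. We work under $\PP_W$, and a prime denotes conditioning on $n_i^+=1$. By reversal symmetry and Lemma~\ref{l:T}(2),
\[
\Cov(F,n_i^\pm)=\pm\tfrac12\Cov(F,Q_i)=0,\qquad-\Cov(Y,n_i^+)=-\tfrac12\Cov(Y,Q_i)=\Gamma .
\]
By Lemma~\ref{l:T}(3), Lemma~\ref{l:cond} applies to $K=n_i^+$ with $\alpha=\eta$, and $\Cov(n_i^+,n_i^-)\le1$. Applied to the pairs $(F,F)$ and $(F,n_i^-)$, it gives
\begin{equation}\label{e:first}
\Var'F=\Var F+O(\eta\Gamma),\qquad\Cov'(F,n_i^-)=O(\eta\sqrt\Gamma).
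\end{equation}

By Lemma~\ref{l:poisson}(2), Lemma~\ref{l:cond} also applies under the primed law to the vector $-\xi$, with $K=n_i^-$ and $\alpha=C\eta$. Hence
\begin{equation}\label{e:second}
\Var_{W-i}F=\Var'F-\Cov'(F,n_i^-)^2+O(\eta\Gamma'),\qquad\Gamma':=\Cov'(Y,n_i^-).
\end{equation}
To bound $\Gamma'$, decompose
\[
2\Gamma=\Cov(Y,-Q_i)=\EE\Cov(Y,n_i^-\mid n_i^+)+\Cov\big(\EE[Y\mid n_i^+],\EE[-Q_i\mid n_i^+]\big).
\]
Both $Y$ and $-Q_i=\sum_{a\ne i}Q_a$ are non-negative combinations of coordinates of $\xi$ at sites other than $i$. By Lemma~\ref{l:stable}(3) their conditional means are non-increasing in $n_i^+$, so the last covariance is non-negative. By the same lemma $\Cov(Y,n_i^-\mid n_i^+)\ge0$. Therefore $\Gamma'\le2\Gamma/\PP_W(n_i^+=1)\le C\Gamma$, using Lemma~\ref{l:poisson}(1). Now combine \eqref{e:first}, \eqref{e:second} and Lemma~\ref{l:T}(2).
\end{proof}

\subsection{Choosing the order of elimination}
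Let $\rho:V\to\{1,\dots,N^d\}$ be a bijection, which we call a \emph{ranking}, and put $\rho_\gh=1$. Define weakened conductances, and the corresponding capacity of a non-empty $B\subseteq V$, by
\[
\tilde q_{ab}=\frac{q_{ab}}{(8\max\{\rho_a,\rho_b\})^{8\gamma}},\qquad
\Capa_\rho(B)=\min_{f|_B=1,\ f_\gh=0}\ \sum_{\{a,b\}\subseteq\bar V}\tilde q_{ab}(f_a-f_b)^2 .
\]

\begin{lemma}\label{l:order}
Suppose that every $W\supsetneq U$ is good. Then $\cE_U(\one_B)\ge\Capa_\rho(B)$ for every non-empty $B\subseteq U$ and every ranking $\rho$.
\end{lemma}

\begin{proof}
Let $\theta$ be the unit current flow from $B$ to $\gh$ for the conductances $\tilde q$, so that $\sum_{\{a,b\}}\theta_{ab}^2/\tilde q_{ab}=1/\Capa_\rho(B)$. For $W\supseteq U$ define
\[
\nu_W(f)=\sum_{\{a,b\}\not\subseteq\bar W}\theta_{ab}(f_a-f_b),\qquad
\mathcal S_W(f)=\sum_{\{a,b\}\subseteq\bar W}S^W_{ab}(f_a-f_b)^2,
\]
where $S^W=T^W-q\ge0$. Since $\theta$ has no divergence outside $\bar U$, $\nu_W(f)$ depends only on the restriction of $f$ to $\bar W$. Let $r_W$ be the least constant with $\nu_W^2\le r_W\mathcal S_W$; thus $r_V=0$. If $r_W<\infty$, then by duality there is an antisymmetric $\varphi$, supported on the pairs with $S^W_{ab}>0$, such that
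\[
\nu_W(f)=\sum_{\{a,b\}\subseteq\bar W}\varphi_{ab}(f_a-f_b),\qquad\sum_{\{a,b\}\subseteq\bar W}\frac{\varphi_{ab}^2}{S^W_{ab}}=r_W .
\]

Let $i\in W\setminus U$. Take any $f$ on $\bar W-i$ and extend it harmonically to $i$. Then $\nu_{W-i}(f)=\nu_W(f)+\sum_{b\in\bar W}\theta_{ib}(f_i-f_b)$, while Proposition~\ref{p:step} gives
\[
\mathcal S_{W-i}(f)\ge\sum_{\{a,b\}\subseteq\bar W-i}S^W_{ab}(f_a-f_b)^2+(1-\gamma)\sum_{b\in\bar W}(S^W_{ib}+q_{ib})(f_i-f_b)^2 .
\]
By Cauchy--Schwarz and $(1-\gamma)^{-1}\le1+2\gamma$,
\[
r_{W-i}\le r_W+2\gamma\sum_{b\in\bar W}\frac{\varphi_{ib}^2}{S^W_{ib}}+(1+2\gamma)\sum_{b\in\bar W}\frac{\theta_{ib}^2}{q_{ib}} .
\]
Let $k=|W\setminus U|$. The sums $\sum_b\varphi_{ib}^2/S^W_{ib}$ add up over $i$ to at most $2r_W$. So one of them is at most $4r_W/k$ as $i$ ranges over the $\lceil k/2\rceil$ sites of largest rank in $W\setminus U$. For this $i$ we have $\rho_i>k/2$ and
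\[
r_{W-i}\le\Big(1+\frac{8\gamma}k\Big)r_W+(1+2\gamma)\sum_{b\in\bar W}\frac{\theta_{ib}^2}{q_{ib}} .
\]

Iterate from $W=V$ down to $U$. Each pair not contained in $\bar U$ enters once, when the first of its sites, $i$, is removed. Its final coefficient is
\[
(1+2\gamma)\prod_{l<k}(1+8\gamma/l)\le e^{2\gamma}(ek)^{8\gamma}\le(8\rho_i)^{8\gamma}.
\]
Hence $r_U+\sum_{\{a,b\}\subseteq\bar U}\theta_{ab}^2/q_{ab}\le1/\Capa_\rho(B)$. For $f=\one_B$, one more application of Cauchy--Schwarz gives
\[
1=\nu_U(f)+\sum_{\{a,b\}\subseteq\bar U}\theta_{ab}(f_a-f_b)\le\big(\cE_U(f)/\Capa_\rho(B)\big)^{1/2}.\qedhere
\]
\end{proof}

The next lemma is the only place where the dimension matters.

\begin{lemma}\label{l:cap}
Let $d\ge3$ and $|t/t_0-1|\le\eta$. Let $B$ consist of $k$ sites of one cell, and of at most half of that cell. Then there is a ranking $\rho$ with
\[
\Capa_\rho(B)\ge k-Ck\eta\log(1/\eps)-C\eps k^2 .
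\]
\end{lemma}

\begin{proof}
Let $z_B$ and $z_o$ be the indices of the cells containing $B$ and $o$, and put $r(z)=1+\min\{|z-z_B|,|z-z_o|\}$. Rank the sites in increasing order of $r$, so that $\rho_a\le Cr(z)^d/\eps$ for $a$ in cell $z$. As $\eps$ is small, $8d\gamma\le1/2$ and $\gamma\log(1/\eps)\le1$. Hence $\tilde q_{ab}\ge c\eps r(z)^{-1/2}$ for $a,b$ in adjacent cells $z\sim z'$, and $\tilde q_{a\gh}\ge c$ for $a$ in cell $z_o$.

Let $f:\bar V\to[0,1]$ attain the capacity, and let $F_z$ be its average over the sites of cell $z$ outside $B$. By Jensen's inequality, the pairs not meeting $B$ contribute at least $c\mathcal H/\eps$ to the capacity, where
\[
\mathcal H=F_{z_o}^2+\sum_{z\sim z'}r(z)^{-1/2}(F_z-F_{z'})^2 .
\]
For $z_*\in\{z_B,z_o\}$, choose nested cubes $\{z_*\}=\Lambda_0\subseteq\Lambda_1\subseteq\cdots$ in $\{1,\dots,M\}^d$ with sides $\min\{2^j,M\}$. By the Poincar\'e inequality on $\Lambda_j$, the squared difference between the averages of $F$ over $\Lambda_{j-1}$ and $\Lambda_j$ is at most
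\[
C2^{j(2-d)}\sum_{z\sim z'\text{ in }\Lambda_j}(F_z-F_{z'})^2\le C2^{j(5/2-d)}\mathcal H .
\]
The square roots are summable because $d\ge3$. So $F_{z_B}$ and $F_{z_o}$ are both within $C\sqrt{\mathcal H}$ of the global average, and $F_{z_B}\le C\sqrt{\mathcal H}$. Cauchy--Schwarz along a shortest path then gives $F_z\le C(1+|z-z_B|)\sqrt{\mathcal H}$. Thus, for $a\in B$,
\[
\sum_bq_{ab}f_b\le C\eps k+C\sum_ze^{-c|z-z_B|}F_z\le C\eps k+C\sqrt{\mathcal H}.
\]

For $a\in B$ and $b\in V$ we have $\tilde q_{ab}\ge q_{ab}\big(1-C\eta(\log(1/\eps)+|a-b|/\ell)\big)$. The same holds for $b=\gh$ without the distance term. By \eqref{e:rows}, $\sum_{b\in\bar V}\tilde q_{ab}\ge1-C\eta\log(1/\eps)$. Since $(1-f_b)^2\ge1-2f_b$, the pairs meeting $B$ contribute
\[
\sum_{a\in B}\sum_{b\in\bar V}\tilde q_{ab}(1-f_b)^2\ge k-Ck\eta\log(1/\eps)-C\eps k^2-Ck\sqrt{\mathcal H}.
\]
Finally, $c\mathcal H/\eps-Ck\sqrt{\mathcal H}\ge-C\eps k^2$.
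\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Proposition~\ref{p:far}]
Let $U\subseteq V$ and suppose that every $W\supsetneq U$ is good, which is vacuous for $U=V$. We show that $U$ is good.

\emph{The means.} Let $S=V\setminus U$. Put $\mu_b=1$ for $b\in\bar U$, and
\[
\mu_b=\frac{\PP_{U+b}(n_b^+=1,\,n_b^-=0)}{\PP_{U+b}(n_b^+=n_b^-=1)}\quad(b\in S),\qquad
\hat m_a=\sum_{b\in\bar V}q_{ab}\mu_b\quad(a\in V).
\]
Count configurations with a distinguished edge out of $a$ by deleting that edge. This shows that $\hat m_a=m_a^U$ for $a\in U$, and that
\[
\hat m_a=\frac{2\,\PP_{U+a}(n_a^+=2,\,n_a^-=1)}{\PP_{U+a}(n_a^+=n_a^-=1)}\qquad(a\in S).
\]
For $b\in S$ the set $U+b$ is good. So Lemma~\ref{l:poisson}(1) gives $\mu_b=(1+O(\delta))/m_b^{U+b}$ and $\hat m_b=(1+O(\delta))m_b^{U+b}$. With $g=\hat m-1$ it follows that $\mu_b-1=-g_b+O(\eta^2)$. Using \eqref{e:rows},
\[
\|g+q(\one_Sg)\|_\infty\le C(\eps^{9/20}+\eta^2).
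\]
By Lemma~\ref{l:scale}(2), $\|g\|_\infty\le C\eps^{9/20}\le\eta$.

\emph{The diagonal.} Let $x\in U$. Choose a set $B$ of $k=\lceil\eps^{-3/4}\rceil$ sites in the cell of $x$, and let $U'=U\cup B$. The means $m_a^{U'}$ are at most $1+\eta$, by hypothesis if $U'\ne U$ and by the previous step otherwise. Lemmas~\ref{l:T}(1), \ref{l:order} and \ref{l:cap} give
\[
ck^2T^{U'}_{xx}\le\sum_{a,b\in B}T^{U'}_{ab}=\sum_{a\in B}m_a^{U'}-\cE_{U'}(\one_B)\le Ck\eta\log(1/\eps)+C\eps k^2 .
\]
Now condition the sites $i\in B\setminus U$ one at a time. Each step starts from a good set. By Lemma~\ref{l:T}(3) and Lemma~\ref{l:poisson}(2) with $J=\{x,i\}$, it changes $T_{xx}$ by $O(\eta\delta^{3/2})$. Therefore
\[
T^U_{xx}\le C_2\eps+\frac{C\eta\log(1/\eps)}k+Ck\eta\delta^{3/2}\le C_2\eps+C\big(\log(1/\eps)+C_1^{3/2}\big)\eps^{23/20},
\]
with $C_2$ independent of $C_1$. Take $C_1=C_2+1$. For small $\eps$ the right side is at most $\delta$, which completes the induction.

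\emph{Conclusion.} Under $\PP_{\{x\}}$, on the event $n_x^+=n_x^-=1$, a cycle through $x$ that avoids $\gh$ is a strand from $x$ to $x$. So $\vartheta_x(t)\le T^{\{x\}}_{xx}/\PP_{\{x\}}(n_x^\pm=1)\le C\delta$ by Lemma~\ref{l:poisson}(1). Similarly, the $\PP_\emptyset$-probability that $x\ne y$ lie on a common strand is at most $2T^{\{x,y\}}_{xy}/\PP_{\{x,y\}}(n_x^\pm=n_y^\pm=1)$. This is at most $C\delta$ by Lemma~\ref{l:T}(4).
\end{proof}

\section{Proofs of the main results}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Let $g_x=\|\psi_x\|\asymp1$ and $\Delta(x,y)=\|\hat\psi_x-\hat\psi_y\|$. By \eqref{e:G},
\[
G_{xy}=g_xg_y\big(1-\tfrac12\Delta(x,y)^2\big),
\]
and neither $g$ nor the pseudometric $\Delta$ depends on $o$. Proposition~\ref{p:local} with $o=x$ gives $\Delta(x,y)\le C\sqrt\eps$ for $|x-y|\le\ell$. By the triangle inequality, $\Delta(x,y)\le C\sqrt\eps(1+\beta|x-y|)$ for all $x,y$. The identity $\sum_yp_{xy}G_{xy}=1$ now yields $1\le g_x(pg)_x\le1+C\eps$. So $g=1+O(\eps)$ by Lemma~\ref{l:scale}(3), and \eqref{e:local} follows.

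Inserting \eqref{e:local} into \eqref{e:tbar} gives $\bar t=t_0(1+O(\eps))$. By Lemma~\ref{l:t},
\begin{equation}\label{e:typical}
|t/t_0-1|\le\eps^{9/20}\quad\text{outside an event of probability }O(\eps).
\end{equation}
For $d\ge3$, Proposition~\ref{p:far} then gives $\langle\vartheta_x\rangle\le C\eps$ for every $x$. By Proposition~\ref{p:local}, $\Delta(x,y)\le C\sqrt\eps$ for all $x,y$, which proves \eqref{e:lro}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cycles}]
Construct $\pi$ as in Lemma~\ref{l:glue}. By \eqref{e:typical} and Proposition~\ref{p:far}, the sites of $I$ lie on $|I|$ distinct strands with probability at least $1-C|I|^2\eps$. Given $X$, the map sending each strand to its successor is a uniform permutation of the strands. The first-return map of a uniform permutation on a fixed subset is uniform. So on this event $\pi_I$ is conditionally uniform, which proves the first claim.

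Taking $|I|=2$, any two distinct sites share a cycle with probability $\frac12+O(\eps)$. Since $N^{-d}\le\eps$, the formula for $C^N_\beta$ follows. For each fixed $k$, as $\eps\to0$, the partition that the cycles induce on $k$ uniformly sampled sites converges to the cycle partition of a uniform permutation of $k$ points. By Kingman's continuity theorem \cite{K}, convergence of all these sampled partitions is equivalent to convergence in law of the ordered block frequencies. The limit here is the Poisson--Dirichlet law with parameter $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mean}]
Let $\tilde D=N^{-d}\sum_{x,y}p_{xy}|x-y|\le C\ell$. By \eqref{e:local},
\begin{equation}\label{e:Dt}
D^N_\beta=\tilde D+O(\eps\ell),
\end{equation}
so it remains to study $\tilde D$.

\emph{The first estimate.} It is trivial for $\beta N\le1$, so assume $\beta N>1$. On $\mathbb Z^d$ put $\Sigma(\beta)=\sum_ze^{-\beta|z|}$, $\bar p_{xy}=A_{xy}/\Sigma$ and $\bar D=\sum_z\bar p_{0z}|z|$. By Poisson summation, $\Sigma$ is a constant multiple of $\sum_{k\in\mathbb Z^d}\beta(\beta^2+4\pi^2|k|^2)^{-(d+1)/2}$. The terms with $k\ne0$ sum to $O(\beta)$, with derivative $O(1)$. Hence
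\[
\bar D=-\Sigma'/\Sigma=(d/\beta)(1+O(\beta^{d+1})).
\]
Let $g=\sqrt\Sigma\,s$ on $V$ and $g=0$ elsewhere, and let $e=g-\one_V$. On $V$ we have $g\asymp1$ and $\bar pe=-e/g+(1-\bar p\one_V)$. Pairing with $e$, and using that $\bar p$ is positive definite, we get
\[
\sum_xe_x^2\le C\sum_{x\in V}(1-\bar p\one_V)_x\le CN^{d-1}/\beta .
\]
Here we used $\sum_x|\one_V(x)-\one_V(x+z)|\le C|z|N^{d-1}$. Since $\sum_y\bar p_{xy}(|x-y|-\bar D)=0$,
\[
N^d(\tilde D-\bar D)=\sum_{x,y\in\mathbb Z^d}\bar p_{xy}g_xg_y(|x-y|-\bar D)=-\frac12\sum_{x,y\in\mathbb Z^d}\bar p_{xy}(g_x-g_y)^2(|x-y|-\bar D).
\]
Writing $g=\one_V+e$ shows that the right side is $O(N^{d-1}/\beta^2)$. With \eqref{e:Dt}, this proves the first estimate.

\emph{The function $f^d$.} Let $\mathcal K_\kappa$ be the operator on $C([0,1]^d)$ with kernel $e^{-\kappa|x-y|}$. For $\kappa>0$ take $\beta=\kappa/N$ and regard $N^{d/2}s_x$ as a function of $x/N$. By Lemma~\ref{l:scale}(1) and the Arzel\`a--Ascoli theorem, it has a subsequential limit $u_\kappa$ with $u_\kappa\mathcal K_\kappa u_\kappa=1$. This limit satisfies $u_\kappa\asymp\max\{\kappa,1\}^{d/2}$, and $\log u_\kappa$ is $\kappa$-Lipschitz. Also $u_0=1$. Two positive solutions $u,v$ coincide, because
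\[
0\le\int(u-v)\,\mathcal K_\kappa(u-v)=-\int\frac{(u-v)^2}{uv}.
\]

The map $(\kappa,w)\mapsto w+\log\mathcal K_\kappa e^w$ is analytic and vanishes at $w_\kappa=\log u_\kappa$. Its derivative in $w$ there is the identity plus the compact operator with kernel $\mathsf p(x,y)=u_\kappa(x)u_\kappa(y)e^{-\kappa|x-y|}$. This kernel is positive semidefinite, so the derivative is invertible. By the implicit function theorem, $w_\kappa$ and $f^d$ are analytic on $[0,\infty)$.

With dots denoting $\kappa$-derivatives, the kernel $\dot{\mathsf p}=\mathsf p\cdot(\dot w(x)+\dot w(y)-|x-y|)$ has zero marginals. Therefore
\[
(f^d)'(\kappa)=-\iint\mathsf p(x,y)\big(|x-y|-\dot w(x)-\dot w(y)\big)^2\,dx\,dy .
\]
The bracket cannot vanish identically, since its values on the diagonal would force $\dot w=0$. So $(f^d)'<0$.

\emph{The second estimate.} Let $\tilde s_x=N^{-d/2}u_{\beta N}(x/N)\asymp\sqrt\eps$. The kernel and $u_{\beta N}$ vary by factors $e^{O(\beta)}$ on cubes of side $1/N$, so $\tilde s_x(A\tilde s)_x=e^{O(\beta)}$. Lemma~\ref{l:scale}(3) with $g=\tilde s/s$ gives $s=\tilde se^{O(\beta)}$. Comparing the sum with the integral, $\tilde D=e^{O(\beta)}(Nf^d(\beta N)+O(1))$. As $\beta\tilde D\le C$ and $\eps\ell\le1$, the second estimate follows from \eqref{e:Dt}. Finally, taking $\beta=\kappa/N$ and $N\to\infty$ in the two estimates gives $f^d(\kappa)=d/\kappa+O(\kappa^{-2})$.
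\end{proof}

\begin{remark}[Optimality of the error]\label{r:sharp}
Let $\Lambda(\beta)=N^{-d}\log\perm(p)$. Differentiating $\sum_{x,y}p_{xy}=N^d$ in $\beta$ gives $2\sum_x\partial_\beta\log s_x=N^d\tilde D$, and so $\Lambda'=\tilde D-D^N_\beta$. By Stirling's formula $\Lambda(0)\to-1$ as $N\to\infty$. Schrijver's inequality \cite{S}, in the form given by Gurvits \cite{G11}, states that $\perm(p)\ge\prod_{x,y}(1-p_{xy})^{1-p_{xy}}$ for every doubly stochastic $p$. Hence $\Lambda(\beta)\ge-1+\frac12N^{-d}\sum p_{xy}^2\ge-1+c\beta^d$. Now $\Lambda'$ is bounded by \eqref{e:Dt}, and $\tilde D\to d/\beta+O(\beta^d)$ as $N\to\infty$. Fatou's lemma therefore gives, for small $\beta$,
\[
\int_0^\beta\limsup_{N\to\infty}\Big(\frac db-D^N_b\Big)\,db\ge c\beta^d .
\]
So $O(\beta^d)$ in \eqref{e:mean} cannot be replaced by $o(\beta^d)$. By the derivation of \eqref{e:Dt}, $\eps$ cannot be replaced by $o(\eps)$ in Theorem~\ref{t:local} either.
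\end{remark}

\begin{thebibliography}{KTW26}
\small
\bibitem[Bet14]{B} V. Betz, Random permutations of a regular lattice, \emph{J. Stat. Phys.} 155 (2014).
\bibitem[BU11]{BU} V. Betz and D. Ueltschi, Spatial random permutations and Poisson--Dirichlet law of cycle lengths, \emph{Electron. J. Probab.} 16 (2011).
\bibitem[BBL09]{BBL} J. Borcea, P. Br\"and\'en and T. M. Liggett, Negative dependence and the geometry of polynomials, \emph{J. Amer. Math. Soc.} 22 (2009).
\bibitem[DH26]{DH} R. Drogin and F. Hern\'andez, Exponential localization of spatial random permutations in one dimension, arXiv:2603.01242.
\bibitem[DLP26]{DLP} D. Duan, H. Lyu and W. Powell, Poisson contingency tables, Gibbs permutations, and entropic optimal transport, arXiv:2610.14616.
\bibitem[EP19]{EP} D. Elboim and R. Peled, Limit distributions for Euclidean random permutations, \emph{Comm. Math. Phys.} 369 (2019).
\bibitem[ES22]{ES} D. Elboim and A. Sly, Infinite cycles in the interchange process in five dimensions, arXiv:2211.17023.
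\bibitem[FM21]{FM} Y. V. Fyodorov and S. Muirhead, The band structure of a model of spatial random permutation, \emph{Probab. Theory Related Fields} 179 (2021); arXiv:1807.05910.
\bibitem[GLU12]{GLU} S. Grosskinsky, A. A. Lovisolo and D. Ueltschi, Lattice permutations and Poisson--Dirichlet distribution of cycle lengths, \emph{J. Stat. Phys.} 146 (2012).
\bibitem[Gur08]{G08} L. Gurvits, Van der Waerden/Schrijver--Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all, \emph{Electron. J. Combin.} 15 (2008).
\bibitem[Gur11]{G11} L. Gurvits, Unleashing the power of Schrijver's permanental inequality with the help of the Bethe approximation, arXiv:1106.2844.
\bibitem[HL72]{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} 25 (1972).
\bibitem[HV07]{HV} J. W. Helton and V. Vinnikov, Linear matrix inequality representation of sets, \emph{Comm. Pure Appl. Math.} 60 (2007).
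\bibitem[Kin78]{K} J. F. C. Kingman, The representation of partition structures, \emph{J. London Math. Soc.} 18 (1978).
\bibitem[KTW26]{KTW} A. Klippel, L. Taggi and W. Wu, Dimer model and random lattice permutations with general weights, arXiv:2609.29671.
\bibitem[KS16]{KS} R. Kyng and S. Sachdeva, Approximate Gaussian elimination for Laplacians: fast, sparse, and simple, \emph{Proc. FOCS} (2016).
\bibitem[LPR05]{LPR} A. S. Lewis, P. A. Parrilo and M. V. Ramana, The Lax conjecture is true, \emph{Proc. Amer. Math. Soc.} 133 (2005).
\bibitem[MSS15]{MSS} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem, \emph{Ann. of Math.} 182 (2015).
\bibitem[McC14]{Mc} P. McCullagh, An asymptotic approximation for the permanent of a doubly stochastic matrix, \emph{J. Stat. Comput. Simul.} 84 (2014).
\bibitem[Muk16a]{M16a} S. Mukherjee, Estimation in exponential families on permutations, \emph{Ann. Statist.} 44 (2016).
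\bibitem[Muk16b]{M16b} S. Mukherjee, Fixed points and cycle structure of random permutations, \emph{Electron. J. Probab.} 21 (2016).
\bibitem[Ope26]{OAI} OpenAI, Spontaneous magnetization in the quantum Heisenberg ferromagnet, preprint (2026), github.com/openai/math.
\bibitem[QT23]{QT} A. Quitmann and L. Taggi, Macroscopic loops in the 3d double-dimer model, \emph{Electron. Commun. Probab.} 28 (2023).
\bibitem[Ree62]{R} I. S. Reed, On a moment theorem for complex Gaussian processes, \emph{IRE Trans. Inform. Theory} 8 (1962).
\bibitem[Sch98]{S} A. Schrijver, Counting 1-factors in regular bipartite graphs, \emph{J. Combin. Theory Ser. B} 72 (1998).
\bibitem[Tag22]{T} L. Taggi, Uniformly positive correlations in the dimer model and macroscopic interacting self-avoiding walk in $\mathbb Z^d$, $d\ge3$, \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem[Tri26]{Tr} R. Tripathi, On the partition function of a class of Mallows model, arXiv:2605.03647.
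\bibitem[Zho23a]{Z1} C. Zhong, The length of the longest increasing subsequence of Mallows permutation models with $L^1$ and $L^2$ distances, arXiv:2303.09688.
\bibitem[Zho23b]{Z2} C. Zhong, Cycle structure of Mallows permutation model with the $L^1$ distance, arXiv:2312.15833.
\end{thebibliography}

\end{document}
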